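\documentclass[11pt]{article}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem{ntheorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\step}[1]{\medskip\noindent #1\par\nopagebreak}
\newcommand{\therule}[1]{\medskip\noindent{\bf #1 Rule:}}

\begin{document}
\title{Nearest phylogenetic trees under relative error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Long evolutionary distances are measured less accurately than short ones, so it is natural to fit a tree to them with small relative error. Let $c$ be the least multiplicative distortion between the data and a tree metric. We determine, up to absolute constants, how closely $c$ can be approached in polynomial time. A tree of distortion $1+O(c^2-1)$ can always be found, and for every large $c$ it is NP-hard to do better than a constant times $c^2$. In particular, data within relative error $\epsilon\le 1$ of a tree can be fitted with relative error $O(\epsilon)$.

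For small errors we prove more. Suppose that a tolerance is prescribed at each scale, and that some tree meets all of these tolerances. Then we can find one tree which meets them all, after each scale and each tolerance is changed by an absolute constant factor.

Both algorithms are built from subdominant ultrametrics.
\end{abstract}

\section{Introduction}

Let $d$ be a table of measured distances between $n$ species. If we ask for the equidistant tree closest to $d$ in the $\ell_\infty$-metric, the answer is a translate of the subdominant ultrametric of $d$ \cite{Chepoi, Farach}; Ardila \cite{Ardila} identified this construction with a tropical projection onto a Bergman fan. That question assumes that all lineages evolve at the same rate, and that all distances are measured equally well. We drop both assumptions. Our basic problem is to find a tree metric $T$ with
\[
d\le T\le c\,d
\]
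and with the \emph{distortion} $c$ as small as possible. Call the optimum $c(d)$. The best guarantee in the literature for general metrics is $(c(d)\log n)^{O(\sqrt{\log\Delta})}$, where $\Delta$ is the ratio of the largest distance to the smallest \cite{Badoiu}. We show that the right answer is $1+O(c(d)^2-1)$.

In Section \ref{section:trees} we collect some facts about tree metrics, and recall how a subdominant ultrametric and a height function determine a tree.

In Section \ref{section:small} we study errors which are small compared with the distances, but which otherwise depend on the scale in an arbitrary way. We construct a single tree which respects the given error bars at all scales, up to absolute constants. Absolute and relative errors are special cases.

In Section \ref{section:large} we allow large errors. We enclose the tree metrics between $d$ and $cd$ in a polytope, and round any point of it to a tree of distortion at most $122c^2$.

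In Section \ref{section:helices} we prove that the exponent $2$ is optimal: for each large constant $c$, it is NP-hard to tell distortion $c$ from distortion $10^{-6}c^2$.

In Section \ref{section:phylo} we combine these results, compare them with earlier work, and state what remains open.

No attempt is made to optimize constants. For background on phylogenetic trees, see \cite[Ch. 7]{Semple}.

\section{Tree metrics and subdominant ultrametrics}\label{section:trees}

Fix a set $X$ with $n\ge2$ elements. A \emph{dissimilarity map} is a symmetric function $d:X\times X\to\R$ which is zero on the diagonal and positive elsewhere. It need not satisfy the triangle inequality. The inputs of our algorithms are rational, and the algorithms are deterministic.

\begin{definition}
A \emph{tree metric} $T$ is the distance function obtained by mapping $X$ into a finite tree with nonnegative edge lengths. Its \emph{distortion} is the least $c$ such that $d\le\lambda T\le cd$ for some $\lambda>0$. The least distortion of a tree metric is denoted $c(d)$.
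\end{definition}

We think of the edges as real segments, and write $T(p,q)$ and $[p,q]$ for the distance and the path between any two points of the tree. For $A\subseteq X$, let $[A]$ be the smallest subtree containing $A$. The \emph{gate} of a point $q$ in a subtree $Y$ is the point $g$ of $Y$ nearest to $q$; it lies on $[q,y]$ for every $y\in Y$. The following facts are standard.

\begin{enumerate}
\item[(T1)] The path $[x_0,x_k]$ is contained in $[x_0,x_1]\cup\cdots\cup[x_{k-1},x_k]$.
\item[(T2)] If $[q,q']$ misses $Y$, then $q$ and $q'$ have the same gate in $Y$.
\item[(T3)] If $[a,a']$ meets $[b,b']$, then $T(a,b)\le T(a,a')+T(b,b')$. Otherwise
\[
T(a,b)+T(a',b')=T(a,b')+T(a',b).
\]
\end{enumerate}

Consider a connected graph with real edge weights $w$. Its \emph{subdominant ultrametric} assigns to two distinct vertices $x,y$ the least number $U(x,y)$ such that they are joined by a path of edges of weight at most $U(x,y)$. It can be read off from a minimum spanning tree \cite{Ardila, Chepoi}. To pass from ultrametrics to general trees we use the Farris transform, as in \cite{Agarwala}.

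\begin{lemma}\label{farris}
Let $h$ be a real function on the vertices such that $w(e)\ge-2h(x)$ whenever $x$ is an end of the edge $e$. Then $U(x,y)\ge-2h(x)$, and
\[
T'(x,y)=U(x,y)+h(x)+h(y)\qquad(x\ne y)
\]
is a tree metric.
\end{lemma}

\begin{proof}
The inequality follows by looking at the first edge of a path from $x$ to $y$. Represent $U$ by a rooted tree in which the last common ancestor of the leaves $x$ and $y$ has depth $-U(x,y)/2$. Give the leaf $x$ depth $h(x)$, and take differences of depths as edge lengths. These lengths are nonnegative, and the resulting metric is $T'$.
\end{proof}

\section{Small errors}\label{section:small}

The following notion is essentially that of a distorted metric \cite{Daskalakis, Mossel}.

\begin{definition}
We say that $T$ is \emph{$(s,\tau)$-close} to $d$ if $|T(x,y)-d(x,y)|\le\tau$ for all $x,y\in X$ such that $\min(T(x,y),d(x,y))\le s$.
\end{definition}

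\begin{ntheorem}\label{small}
There are an absolute constant $C$ and a polynomial-time algorithm with the following property. The input is a dissimilarity map $d$, scales $s_1,\ldots,s_m>0$, and tolerances $0\le\tau_i\le s_i$. If some tree metric is $(Cs_i,\tau_i)$-close to $d$ for all $i$, then the output is a tree metric which is $(s_i,C\tau_i)$-close to $d$ for all $i$.
\end{ntheorem}

We wish to apply Lemma \ref{farris}, with $h(x)$ playing the part of the distance from a root to $x$. The measured distance to the root will not do: for a close pair $x,y$ we need $h(x)-h(y)$ to high accuracy. We will instead measure this difference from a nearby species on the side of the root. An isolated group of species may have no such neighbor, and so each group will be given a root of its own.

We begin with a normalization. Go through the pairs $(s_i,\tau_i)$ in decreasing order of scale. Keep the first, and keep a later one only if its tolerance is less than half of the last tolerance kept. The conclusion for the kept pairs implies the conclusion for the others, with $C$ doubled. Now multiply all scales by an absolute constant $B\ge8$, to be chosen later. We may thus assume that
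\[
s_1\ge\cdots\ge s_m,\qquad \tau_{i+1}\le\tau_i/2,\qquad \tau_i\le s_i/B,
\]
and that an unknown tree metric $T$ is $(50s_i,\tau_i)$-close to $d$ for all $i$. We must find $T'$ which is $(s_i/8,O(\tau_i))$-close to $d$ for all $i$. The constants implied by $O(\cdot)$ are absolute, and do not depend on $B$.

A pair $xy$, possibly with $x=y$, is an \emph{$i$-link} if $d(x,y)\le4s_i$. Then $T(x,y)\le5s_i$. The connected components of the graph of $i$-links are the \emph{$i$-clusters}. A triple $(a,b,\alpha)$ with $0\le\alpha\le d(a,b)$ is a \emph{landmark} on $ab$. It \emph{names} the point of $[a,b]$ at distance $\min(\alpha,T(a,b))$ from $a$. Landmarks allow us to refer to points of the unknown tree.

\begin{lemma}\label{gate}
Let $S$ be an $i$-cluster, and let $\rho$ be named by a given landmark on an $i$-link of $S$. Let $F$ be a nonempty set of $i$-links of $S$ which form a connected graph with vertex set $A$. Then we can compute a landmark on a link of $F$ which names a point within $O(\tau_i)$ of the gate of $\rho$ in $[A]$.
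\end{lemma}

\begin{proof}
Write $s=s_i$ and $\tau=\tau_i$. Let $(a,b,\alpha)$ be the given landmark, and $g$ the gate. Walk along $i$-links from $a$ to a point of $A$, and stop at the first point $z$ such that $d(z,u)\le12s$ for some $u\in A$. If $z=a$, put
\[
q=\rho,\qquad f(u)=\max\bigl(d(a,u)-\alpha,\ d(b,u)-d(a,b)+\alpha\bigr).
\]
Otherwise put $q=z$ and $f(u)=d(z,u)$.

In the second case, each point $v$ visited before $z$ has $T(v,u)>11s$ for all $u\in A$. By (T3), the path of a link at $v$ misses the paths of the links of $F$, whose union is $[A]$. This applies to $ab$ and to all the links that we walked along. So by (T1) and (T2), $g$ is the gate of $q$ in both cases.

We have $T(q,z)\le5s$, so $T(q,g)\le18s$ and $T(z,g)\le23s$. Call a link of $F$ \emph{near} if both of its ends $u$ satisfy $d(z,u)\le30s$. Any link of $F$ whose path contains $g$ is near. If $u$ is an end of a near link, then $|f(u)-T(q,u)|\le2\tau$. When $q=\rho$, this follows from the identity
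\[
T(\rho,u)=\max\bigl(T(a,u)-T(a,\rho),\ T(b,u)-T(b,\rho)\bigr).
\]

Choose a near link $xy$ which minimizes $f(x)+f(y)-d(x,y)$. This quantity is within $5\tau$ of twice the distance from $q$ to $[x,y]$. Hence the gate $g'$ of $q$ in $[x,y]$ satisfies $T(g,g')=T(q,g')-T(q,g)\le5\tau$. Moreover
\[
T(x,g')=\tfrac12\bigl(T(q,x)-T(q,y)+T(x,y)\bigr).
\]
We may therefore take the landmark $(x,y,\beta)$, where $\beta$ is the number in $[0,d(x,y)]$ closest to $\frac12(f(x)-f(y)+d(x,y))$.
\end{proof}

The algorithm applies three rules in turn. In them, $K_0$ and $K$ are large absolute constants, chosen in this order.

\therule{Root} Give each $1$-cluster one of its points $a$ as its root, named by $(a,a,0)$. For $i=1,\ldots,m-1$, obtain the root of each $(i+1)$-cluster from the root of the $i$-cluster containing it, by applying Lemma \ref{gate} to the set of its $(i+1)$-links.

\medskip

Write $\rho_i(x)$ for the root of the $i$-cluster of $x$, or just $\rho_i$ when the cluster is clear. If $xy$ is an $i$-link and $p$ is the gate of $\rho_i$ in $[x,y]$, then
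\begin{equation}\label{slope}
T(\rho_i,x)-T(\rho_i,y)=2T(x,p)-T(x,y).
\end{equation}
So Lemma \ref{gate} with $F=\{xy\}$ gives a number $\delta_i(x,y)$ within $O(\tau_i)$ of (\ref{slope}).

\therule{Height} By linear programming, find $h:X\to\R$ such that $|h(x)-h(y)-\delta_i(x,y)|\le K_0\tau_i$ for all $i$ and all $i$-links $xy$.

\medskip

Call a pair $e=uv$ of distinct points an \emph{$i$-step} if $d(u,v)\le s_i$. The \emph{level} $\ell(e)$ of a $1$-step is the largest such $i$.

\therule{Weight} Give each $1$-step $e=uv$ the weight
\[
w(e)=d(u,v)-h(u)-h(v)+2K\tau_{\ell(e)}.
\]
Apply Lemma \ref{farris} to each component of the graph of $1$-steps. Join the resulting trees by edges of length $s_1$, and call the result $T'$.

\begin{proof}[Proof of Theorem \ref{small}]
There are five steps. No implied constant in them depends on $K$.

\step{1. The height rule can be carried out.}

Define
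\[
H_i(x)=\sum_{j<i}T(\rho_j(x),\rho_{j+1}(x))+T(\rho_i(x),x).
\]
By the root rule, $\rho_{i+1}(x)$ is within $O(\tau_i)$ of a point of $[\rho_i(x),x]$. Hence $H_{i+1}-H_i=O(\tau_i)$, and summing a geometric series gives $H_m-H_i=O(\tau_i)$. On an $i$-cluster, $H_i$ differs from $T(\rho_i,\cdot)$ by a constant. So $h=H_m$ is a solution if $K_0$ is large enough. Whichever solution we find, it satisfies
\begin{equation}\label{height}
h(x)-h(y)=T(\rho_i,x)-T(\rho_i,y)+O(\tau_i)\quad\text{for every $i$-link $xy$.}
\end{equation}

\step{2. $T'$ is a tree metric, and $T'(x,y)\le d(x,y)+2K\tau_i$ for every $i$-step $xy$.}

By (\ref{height}), a step $e=uv$ has $|h(u)-h(v)|\le d(u,v)+O(\tau_{\ell(e)})$. Thus the hypothesis of Lemma \ref{farris} holds if $K$ is large enough. The upper bound follows from $U(x,y)\le w(xy)$.

\step{3. Each step of an optimal path gives a lower bound on $T'$.}

Let $x\ne y$ lie in the same component of the graph of $1$-steps. Fix a path $Q$ of steps from $x$ to $y$ whose weights are at most $U(x,y)$. Put $A_x=h(x)+U(x,y)/2$ and $A_y=h(y)+U(x,y)/2$. These numbers are nonnegative, and their sum is $T'(x,y)$.

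Suppose that $e=uv$ is a $j$-step of $Q$, and that $p\in[u,v]$ has $T(x,p)\le2s_j$. Then $xu$ and $xv$ are $j$-links. Writing $r=T(\rho_j(x),\cdot)$, we get from (\ref{height})
\[
2A_x\ge w(e)+2h(x)=T(u,v)-r(u)-r(v)+2r(x)+2K\tau_{\ell(e)}+O(\tau_j).
\]
Since $r(u)+r(v)-T(u,v)\le2r(p)$, there is an absolute constant $\kappa$ such that
\begin{equation}\label{dip}
A_x\ge r(x)-r(p)+K\tau_{\ell(e)}-\kappa\tau_j.
\end{equation}
The same holds with $y$ in place of $x$. We take $B>8\kappa$ and $K\ge9\kappa$.

\step{4. If $xy$ is an $i$-step, then $T'(x,y)\ge d(x,y)-O(\tau_i)$.}

For $j\le i$, let $p_j$ be the gate of $\rho_j$ in $[x,y]$. Comparing (\ref{slope}) and (\ref{height}) at the levels $i$ and $j$, we see that $T(p_i,p_j)=O(\tau_j)$. By (T1), the path of some step $e$ of $Q$ contains $p_i$. Let $j=\min(i,\ell(e))$, and add the inequalities (\ref{dip}) for $x$ and $y$, with $p=p_i$. Since $r(x)+r(y)-2r(p_j)=T(x,y)$, we obtain
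\[
T'(x,y)\ge T(x,y)+2K\tau_{\ell(e)}-O(\tau_j).
\]
If $j=\ell(e)$, the right hand side is at least $T(x,y)$ for $K$ large enough. Otherwise $j=i$. The claim follows in either case.

\step{5. If $d(x,y)>s_i$, then $T'(x,y)>s_i/8$.}

This is clear if $x$ and $y$ are in different components, so we may use the notation of step 3. Let $L=T(x,y)$; then $L\ge s_i/2$. Consider the steps of $Q$ whose paths meet $[x,y]$, and let $j$ be the minimum of $i$ and their levels. They are $j$-steps which cover $[x,y]$. Two $j$-steps whose paths meet lie in the same $j$-cluster by (T3), so $x$ and $y$ lie in the same $j$-cluster.

By symmetry, assume that the gate of $\rho_j$ in $[x,y]$ is at distance at least $L/2$ from $x$. Let $\mu=\min(L/2,s_j)\ge s_i/4$, and apply (\ref{dip}) to the point of $[x,y]$ at distance $\mu$ from $x$. We get $A_x\ge\mu-\kappa\tau_j$, which is enough if $\kappa\tau_j<\mu/2$.

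Otherwise $\mu\le2\kappa\tau_j<s_j/4$. This forces $j<i$ and $L=2\mu\le4\kappa\tau_j<s_j$. Since $j<i$, the path of some step of $Q$ of level exactly $j$ meets $[x,y]$. Applying (\ref{dip}) at a common point gives $A_x\ge-L+8\kappa\tau_j\ge L\ge s_i/2$.

\medskip

By steps 2, 4 and 5, $T'$ is as close to $d$ as required.
\end{proof}

\section{Large errors}\label{section:large}

When errors exceed the distances themselves, we can no longer locate gates accurately. However, some quartets are still resolved by the data, and each of them imposes a linear equation on the tree.

\begin{definition}
For $c\ge1$, let $P_c(d)$ be the polytope of metrics $t$ on $X$ such that $d\le t\le cd$ and
\begin{equation}\label{quartet}
t(a,b)+t(a',b')=t(a,b')+t(a',b)
\end{equation}
for all $a,a',b,b'\in X$ with $d(a,b)>c\,(d(a,a')+d(b,b'))$.
\end{definition}

This polytope is given by $O(n^4)$ constraints. By (T3), it contains every tree metric between $d$ and $cd$.

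\begin{ntheorem}\label{large}
From any $t\in P_c(d)$ we can compute, in polynomial time, a tree with vertex set exactly $X$ whose metric $T'$ satisfies $d\le T'\le122\,c^2d$.
\end{ntheorem}

We build a tree recursively on each set $S\subseteq X$ with a base point $p\in S$, starting from $S=X$ and any $p$. Give the complete graph on $S$ the weights
\[
w_p(uv)=c^2d(u,v)-\tfrac1{30}\min\bigl(t(p,u),t(p,v)\bigr),
\]
so that edges far from $p$ receive a discount. Let $\sigma=\sigma(S,p)$ be the largest value of the subdominant ultrametric of $w_p$, that is, the least number such that the edges of weight at most $\sigma$ connect $S$. If $S=\{p\}$, we set $\sigma=0$ and stop. Otherwise $\sigma>0$, because the edges at $p$ have positive weight, and we apply two rules.

\therule{Cutting} Delete the edges of weight greater than $\sigma/2$. This splits $S$ into at least two components.

\therule{Grafting} In each component $S'$, choose a point $p'$ which minimizes $t(p,p')$, and build the tree of $(S',p')$. If $p'\ne p$, attach $p'$ to $p$ by an edge of length $t(p,p')$.

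\medskip

For example, let $X=\{0,1,\ldots,100\}$ with $t=d$ the usual distance, and let $c=1$ and $p=0$. Then $\sigma=1$, and the components are $\{0\},\ldots,\{14\}$ and $\{15,\ldots,100\}$. The points $1,\ldots,15$ are attached to $0$, and the process starts again at $15$. We obtain a caterpillar with spine $0,15,30,\ldots$.

The main point is that moving the base point makes progress towards every point of $S'$ at once, just as it would if $t$ were a tree metric.

\begin{lemma}\label{progress}
In the grafting rule, let $r=t(p,p')$. Then $\sigma(S',p')\le\sigma/2+r/30$, and every $u\in S'$ satisfies
\[
t(p',u)\le t(p,u)-r+5(\sigma+r/30).
\]
\end{lemma}

\begin{proof}
The first claim holds because $w_{p'}\le w_p+r/30$.

For the second, put $R(x)=\sigma+t(p,x)/30$. An edge $xx'$ of weight at most $\sigma$ has $c^2d(x,x')\le R(x)$. Take a path $p=a_0,\ldots,a_k=p'$ of such edges in $S$. Let $a=a_j$ be its first point such that
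\[
t(a,b)\le R(a)+R(b)\quad\text{for some }b\in S'.
\]
There is one, since $p'$ qualifies. If $i<j$ and $yy'$ is a surviving edge of $S'$, then
\[
c\,d(a_i,y)\ge t(a_i,y)>R(a_i)+R(y)\ge c^2\bigl(d(a_i,a_{i+1})+d(y,y')\bigr).
\]
So (\ref{quartet}) applies, and $t(a_i,\cdot)-t(a_{i+1},\cdot)$ takes the same value at $y$ and $y'$. The surviving edges connect $S'$. Summing over $i<j$, we find that $t(p,\cdot)-t(a,\cdot)$ is constant on $S'$. With $z=t(a,p')$, this says that
\begin{equation}\label{shift}
t(p,y)=t(a,y)+r-z\qquad(y\in S').
\end{equation}

Let $s=t(a,b)$. Since $t(p,b)\ge r$, equation (\ref{shift}) gives $z\le s$. It also gives $t(p,b)\le r+s$, while $t(p,a)\le r+z\le r+s$. Therefore $s\le2\sigma+(r+s)/15$, so $s\le\frac{15}{7}(\sigma+r/30)$. Finally, by (\ref{shift}) again,
\[
t(p',u)\le z+t(a,u)=t(p,u)-r+2z\le t(p,u)-r+2s.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
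The cutting rule is applied at most $n-1$ times. Each edge of the tree has its $t$-length, so $T'\ge t\ge d$.

\step{1. For every pair $(S,p)$ in the recursion and every $u\in S$, we have $T'(p,u)\le2t(p,u)+20\sigma(S,p)$.}

This is trivial for $|S|=1$. Otherwise let $u\in S'$. By induction and Lemma \ref{progress},
\begin{align*}
T'(p,u)&\le r+2t(p',u)+20\sigma(S',p')\\
&\le r+2\bigl(t(p,u)-r+5\sigma+r/6\bigr)+10\sigma+2r/3\\
&=2t(p,u)+20\sigma.
\end{align*}

\step{2. $T'\le122c^2d$.}

Consider the pair $(S,p)$ at which $u$ and $v$ fall into different components, and let $\mu=\min(t(p,u),t(p,v))$. The edge $uv$ was deleted, so $\mu/30+\sigma/2<c^2d(u,v)$. By step 1,
\[
T'(u,v)\le2\bigl(2\mu+t(u,v)\bigr)+40\sigma\le120c^2d(u,v)+2c\,d(u,v).\qedhere
\]
\end{proof}

\section{Helices}\label{section:helices}

The square in Theorem \ref{large} arises because we compare $t$ with $d$ twice. We now show that no efficient algorithm avoids it, unless $\mathrm{P}=\mathrm{NP}$.

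\begin{ntheorem}\label{hard}
For every fixed $c\ge10^6$, it is NP-hard to distinguish metrics with $c(d)\le c$ from metrics with $c(d)>10^{-6}c^2$. For every fixed $\delta>0$, it is NP-hard to approximate $c(d)$ within a factor $n^{1/3-\delta}$.
\end{ntheorem}

The metric will consist of several nearly coincident copies of a long helix. A tree of small distortion has to lay all of them along one path, but it may slide each copy by a whole number of turns. We sample certain short arcs of the copies very densely. Two such arcs cannot occupy the same place in the tree, and this lets us forbid chosen differences between the shifts.

We reduce from $3$-colorability, which is NP-complete \cite{Garey}. Let $G=(V,E)$ be a graph with $0\notin V$, let $M=|V|+|E|$, and let $N\ge8$ be an even integer. Put $L=4N(M+1)$. For each $v\in V\cup\{0\}$ take a \emph{copy}, consisting of the points $(v,s)$ where $s\in[0,L]$ is a multiple of $N^{-2}$.

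To \emph{mark} a copy at an integer $j$ with \emph{grade} $k\in\{1,\ldots,N\}$, we add points which divide each of its gaps inside $[j-\frac14,j+\frac14]$ into $\lceil N/k\rceil$ equal parts. The gaps there are now at most $k/N^3$. All points of the copy in this closed interval are called \emph{marked}. Assign the numbers $4N,8N,\ldots,4NM$ bijectively to the vertices and edges of $G$, writing them as $z_v$ and $z_e$. Then place the following marks.

\begin{enumerate}
\item[(i)] For each edge $e=uv$, mark the copies $u$ and $v$ at $z_e$ with grade $1$.
\item[(ii)] For each vertex $v$, mark the copy $v$ at $z_v$ with grade $1$. For each integer $k\in[-N,N]$ other than $0,1,2$, mark the copy $0$ at $z_v+k$ with grade $|k|$.
\end{enumerate}

Let $X$ be the union of the copies. Writing $\|s\|$ for the distance from $s$ to the nearest integer, define the metric
\[
d\bigl((v,s),(v',s')\bigr)=\|s-s'\|+\frac{|s-s'|}{N}+
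\begin{cases}0&\text{if }v=v',\\ 1/N&\text{if }v\ne v'.\end{cases}
\]
A mark of grade $k$ has $O(N^3/k)$ points, so $n=|X|=O(M^2N^3\log N)$.

\begin{lemma}\label{yes}
If $G$ is $3$-colorable, then $c(d)\le15N$.
\end{lemma}

\begin{proof}
Let $k_v\in\{0,1,2\}$ be a proper coloring, and put $k_0=0$. Attach $(v,s)$ to the point $s+k_v$ of a line, by an edge of length $0$ if it is marked and $1/N$ otherwise. Let $T$ be the resulting tree metric. It suffices to show that $d/5\le T\le3Nd$. Consider two distinct points $(v,s)$ and $(v',s')$, and let $D=|s-s'|$.

Suppose that $v=v'$. Then $d\le2D\le2T$. If both points are marked, then $T=D\le Nd$. Otherwise $D\ge N^{-2}$, so $d\ge N^{-2}$ and $T\le D+2/N\le3Nd$.

Suppose that $v\ne v'$. Then $T\le D+3\le3Nd$. By (i) and (ii), marks of different copies are shifted to different integers. So $T\ge1/2$ if both points are marked, and $T\ge1/N$ in any case. Also $\|s-s'\|\le T$ and $D\le T+2$. Hence $d\le2T+3/N\le5T$.
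\end{proof}

\begin{lemma}\label{no}
If $c(d)\le N^2/976$, then $G$ is $3$-colorable.
\end{lemma}

\begin{proof}
Let $T_0$ be a tree metric with $d\le T_0\le c(d)\,d$. Since $T_0\in P_1(T_0)$, Theorem \ref{large} gives a tree with vertex set $X$ whose metric $T$ satisfies
\[
d\le T\le\tfrac18N^2d.
\]
(Gupta's theorem \cite{Gupta} does this with $8$ in place of $122$.) Consecutive points of a copy, separated by a gap $\eta$, are at $T$-distance at most $N^2\eta/4\le1/4$.

\step{1. Each copy has an integer shift.}

Define a real function $\theta$ on the tree as follows. Put $\theta(0,0)=0$. Moving away from $(0,0)$ along an edge from $(v,s)$ to $(v',s')$, let $\theta$ change linearly, by an amount which is congruent to $s'-s$ modulo $1$ and has absolute value $\|s-s'\|$. Then $\theta$ is $1$-Lipschitz, and $\theta(v,s)-s$ is always an integer. Between consecutive points of a copy this integer changes by less than $1$, so
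\[
\theta(v,s)=s+k_v
\]
for some integers $k_v$. We have $k_0=0$ and $|k_v|\le T((0,0),(v,0))\le N/8$.

\step{2. Suppose that distinct copies $u,v$ are marked at $j,j'$ with grades $k,k'$, and that $j+k_u=j'+k_v$. Then $k+k'\ge4\max(1,|j-j'|)$.}

The number $j+k_u$ lies in $[2N,L-2N]$. Choose a point $y$ on the path from $(0,0)$ to $(0,L)$ where $\theta$ takes this value. It is at distance at least $2N$ from both ends of the path. The points $(u,0)$ and $(u,L)$ are within $N/8$ of these ends. So by (T1), $y$ lies on the path from $(u,0)$ to $(u,L)$, and hence on the path between two consecutive points of the copy $u$.

Both of these points are within $1/4$ of $y$. Comparing values of $\theta$, we see that both belong to the mark at $j$, so the gap between them is at most $k/N^3$. Thus some point $(u,s)$ with $|s-j|\le1/4$ is within $k/(4N)$ of $y$. Likewise, some $(v,s')$ with $|s'-j'|\le1/4$ is within $k'/(4N)$ of $y$. Therefore
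\[
\frac{\max(1,|j-j'|)}{N}\le\frac{|s-s'|+1}{N}\le d\bigl((u,s),(v,s')\bigr)\le\frac{k+k'}{4N}.
\]

\step{3. The shifts form a proper $3$-coloring.}

If $k_v\notin\{0,1,2\}$, apply step 2 to the mark of $v$ at $z_v$ and the mark of $0$ at $z_v+k_v$. We get $1+|k_v|\ge4|k_v|$, which is false. If $k_u=k_v$ for an edge $e=uv$, the two marks at $z_e$ give $2\ge4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hard}]
For the first claim take $N=2\lfloor c/30\rfloor$. Then $15N\le c$ and $N^2/976>10^{-6}c^2$, and Lemmas \ref{yes} and \ref{no} apply. For the second take $N=2M^q$, with $q$ a large integer depending on $\delta$. The two lemmas give a gap of $N/14640$, while $n=O(N^{3+2/q}\log N)$.
\end{proof}

\section{Phylogenetic trees}\label{section:phylo}

We can now say how well measured data can be matched by a tree in polynomial time.

\begin{ntheorem}\label{main}
There is a polynomial-time algorithm which, given any dissimilarity map $d$, finds a tree metric of distortion
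\[
1+O\bigl(c(d)^2-1\bigr).
\]
Conversely, if $\mathrm{P}\ne\mathrm{NP}$ and a polynomial-time algorithm always achieves distortion $f(c(d))$ for a nondecreasing function $f$, then $f(c)>10^{-6}c^2$ for all $c\ge10^6$.
\end{ntheorem}

\begin{proof}
The second statement follows from Theorem \ref{hard}. For the first we compute several trees, and return the one of least distortion.

Find the least $c\in\{1,2,4,\ldots\}$ for which $P_c(d)$ is nonempty, and apply Theorem \ref{large}. This takes polynomial time, since a star shows that $c(d)$ is at most the ratio of the largest distance to the smallest. The tree has distortion at most $488\,c(d)^2$. That suffices if $c(d)\ge1+1/(4C^2)$, where $C\ge1$ is the constant of Theorem \ref{small}.

Next suppose that $c(d)\le1+\epsilon$, where $\epsilon\le1/(2C^2)$. Let the $s_i$ be the positive values of $d$, and let $\tau_i=C\epsilon s_i$. A tree metric between $d$ and $(1+\epsilon)d$ is $(Cs_i,\tau_i)$-close to $d$. So Theorem \ref{small} gives $|T'-d|\le C^2\epsilon d$, and $T'$ has distortion at most $1+4C^2\epsilon$.

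We do not know the best $\epsilon$, so we try $0$ and the numbers $2^{-k}\le1/(2C^2)$, discarding any run that fails to produce a tree. Polynomially many values of $k$ are enough. Indeed, if $d$ is not a tree metric then it violates the four-point condition \cite[Ch. 7]{Semple}: for some four points, not necessarily distinct, one of the three pairings has a larger sum of distances than the other two. Then $c(d)$ is at least the ratio of the two largest sums, which is a rational number greater than $1$ of polynomial size.
\end{proof}

Let us compare these results with what was known. For equidistant trees, relative error reduces to absolute error by taking logarithms, and the subdominant ultrametric solves both problems. For general trees, the basic result concerns absolute error.

\begin{theorem}\cite{Agarwala}
A tree metric whose $\ell_\infty$-distance to the data is at most $3$ times the optimum can be found in polynomial time. Achieving a factor below $9/8$ is NP-hard.
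\end{theorem}

Up to the constant, the first statement is Theorem \ref{small} with one very large scale. A single finite scale is the setting of Mossel \cite{Mossel} and of Daskalakis, Mossel and Roch \cite{Daskalakis}, and Gronau, Moran and Snir \cite{Gronau} let the noise depend on the distance. The idea of trusting only short distances comes from this line of work, whose aim is to recover edges of the true tree. Theorem \ref{small} instead controls the fitted distances, each with the accuracy available at its own scale, and it assumes nothing about edge lengths or depth. For instance, errors in distances estimated from sequences typically grow exponentially. If the data are $(s,\eta e^s)$-close to a tree for all $s$, we get one tree with error $O(\eta e^{Cs})$ at each of any finitely many scales $s$ satisfying $\eta e^{Cs}\le s$.

For relative error, the closest earlier result is the following.

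\begin{theorem}\cite{Badoiu}
Given a metric $d$ whose largest and smallest distances have ratio $\Delta$, a tree metric of distortion $(c(d)\log n)^{O(\sqrt{\log\Delta})}$ can be found in polynomial time. If $d$ is the metric of an unweighted graph, distortion $O(c(d))$ can be achieved.
\end{theorem}

Chepoi, Dragan, Newman, Rabinovich and Vax\`es \cite{Dragan} improved the second bound to $6c(d)$, and suggested that for general metrics every constant factor might be NP-hard. Theorem \ref{main} shows that this is so, that the true loss is a factor of order $c(d)$, and that neither $n$ nor $\Delta$ need appear. Close to distortion $1$, Abraham et al.\ \cite{Abraham} obtained $(1+\epsilon)^{O(\log n)}$ under a different hypothesis, a relaxed four-point condition. Our cutting rule is related to the layering partitions used in \cite{Badoiu, Dragan} and to the star decompositions of \cite{Elkin}. The rigidity of the helices is a form of the fact that a long cycle is far from every tree \cite{Rabinovich}.

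One question is left open. If $d$ is a metric, its minimum spanning tree has distortion at most $n-1$. Taking the better of this tree and the tree of Theorem \ref{large}, we come within a factor $O(\sqrt n)$ of $c(d)$. Both trees have vertex set $X$, and we may give every edge its $d$-length. So the same factor holds for spanning trees of minimum dilation in any metric, where $\tilde O(n^{14/15})$ was recently obtained in the Euclidean plane \cite{deBerg}. Theorem \ref{hard} excludes $n^{1/3-\delta}$. We have determined the best guarantee as a function of $c(d)$, but not the best exponent of $n$, which lies between $1/3$ and $1/2$.

\end{document}
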